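\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Post}{\operatorname{Post}}
\newcommand{\Bern}{\operatorname{Bern}}
\newcommand{\PRGG}{\mathbb P_{\mathrm{RGG}}}
\newcommand{\PER}{\mathbb P_{\mathrm{ER}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}

\title{The Detection Threshold for Spherical Random Geometric Graphs\\ with an Arbitrary Kernel}
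\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random geometric graph (RGG) with kernel $K$ places $n$ independent uniform points on the unit sphere in $\mathbb R^d$ and joins each pair with probability $K(\ip{x_i}{x_j})$. The threshold for distinguishing it from the Erd\H{o}s--R\'enyi graph of the same density $p$ has been known only for special families of kernels. We treat every measurable kernel, allowed to depend on $n$, at every density $1/n\le p\le 1/2$ and in every dimension $d\ge(\log n)^{40}$. The threshold is set by three tests: signed triangles, signed four-cycles, and a search over the latent positions at a finite resolution. The criterion for the two cycle counts is exact. The criterion for the third test is sharp up to a constant factor when $K=O(p)$, and up to a factor $O(\log^3n)$ always. For dense graphs this gives a formula for the threshold in terms of the eigenvalues of $K$ alone, which is a corrected form of the spectral conjecture of Mao, Wu and Xu.

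The proof iterates a cavity inequality to logarithmic depth, which bounds the KL divergence by the Fourier weight of small connected subgraphs. Cutting each subgraph along a minimum vertex cut then shows that triangles and four-cycles dominate this weight.
\end{abstract}

\tableofcontents

\section{Introduction}

In a latent space model of a network, the chance of an edge depends on unobserved positions of its endpoints. This paper concerns the standard high-dimensional model of this kind. Let $d\ge3$, and let $K:[-1,1]\to[0,1]$ be measurable. Both may depend on $n$. Draw $x_1,\dots,x_n$ independently and uniformly from $\Sph$. Given these points, draw the edge indicators $A_{ij}\sim\Bern(K(\ip{x_i}{x_j}))$ independently for $i<j$. Write $\PRGG$ for the law of the resulting graph $G$, and $\PER$ for the law of $G(n,p)$ with $p=\E K(\ip{x_1}{x_2})$. By passing to the complement graph we may assume $p\le1/2$.

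The detection problem, posed in \cite{BDER}, asks when $\TV(\PRGG,\PER)$ tends to zero and when it tends to one. It has been solved for several families of kernels, by different methods.
\begin{itemize}
\item For the hard kernel $K(t)=\mathbf 1\{t\ge t_p\}$, signed triangles succeed when $d\ll(nh(p))^3$, where $h$ is the binary entropy \cite{BDER,LMSY}. The matching converse was proved for constant $p$ in \cite{BDER}, for $p\ge n^{-1/5}\operatorname{polylog}n$ in \cite{HMS}, and for $p\gtrsim n^{-2/3}/\log n$ by Du, Mao, Sun, Wu and Xu \cite{DMSWXa}. The same authors then reached $np\ge n^{\Omega(1)}$ \cite{DMSWXb}.
\item For a fixed smooth kernel with $K'(0)\neq0$, the threshold is $d\asymp n^{3/4}$ \cite{MWX}. Huang and Li \cite{HL} treated fixed dense kernels with a cusp, a jump or a flat point at the origin, and found cases where four-cycles beat triangles.
\item For dense polynomial kernels of bounded degree, Luo \cite{Luo} showed that the threshold is the minimum of three scales, which come from triangles, four-cycles and an exhaustive search.
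\end{itemize}
Mao, Wu and Xu \cite{MWX} proposed a single answer for all kernels. Their spectral conjecture says that the signed triangle count always attains the threshold. The examples in \cite{Luo,HL} refute it, and leave open what the general answer is. We give it here.

Let $\kappa=(K-p)/\sqrt{p(1-p)}$. The integral operator with kernel $\kappa(\ip xy)$ acts as a scalar $\lambda_m$ on the spherical harmonics of degree $m$, a space of dimension $N_m$. Set
\[
\tau_k=\sum_{m\ge1}N_m\lambda_m^k,\qquad w_m=N_m\lambda_m^2,\qquad w_{\le m}=\sum_{j=1}^m w_j,\qquad
\mathsf S=n^3\tau_3^2+n^4\tau_4^2 .
\]
Up to constants, $\mathsf S$ is the sum of the squared signal-to-noise ratios of the signed triangle and four-cycle counts. Next, let $x^\epsilon$ be a uniform point of the cap $\{z\in\Sph:\ip zx\ge1-\epsilon\}$, drawn with fresh randomness. With $I$ denoting mutual information, define
\begin{equation}\label{eq:gamma}
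I_\epsilon=I(A_{12};x_1^\epsilon,x_2^\epsilon),\qquad
\gamma=\sup_{0<\epsilon\le1/2}\frac{I_\epsilon}{d\log(1/\epsilon)},\qquad M=\frac{\|K\|_\infty}{p}.
\end{equation}
Thus $n\gamma$ compares the information carried by the edges at one vertex with the cost of describing its position, at the most favorable resolution.

\begin{theorem}[Main result]\label{thm:main}
There are universal constants $c,C>0$ such that the following holds for every sequence of dimensions and measurable kernels with $1/n\le p\le1/2$.
\begin{enumerate}
\item[(a)] If $d\ge(\log n)^{40}$, $\mathsf S\le c$ and $n\gamma\le c/\min\{M,\log^3n\}$, then
\[
\KL(\PRGG\|\PER)\le C\,\mathsf S+o(1).
\]
\item[(b)] If $\mathsf S\to\infty$, or if $n\gamma\ge10$ for all large $n$, then $\TV(\PRGG,\PER)\to1$. Moreover, $\TV(\PRGG,\PER)\to0$ implies $\mathsf S\to0$.
\end{enumerate}
\end{theorem}

Part (a) is the main contribution and is proved in Section~\ref{sec:proof}. Part (b) and the two corollaries below are proved in Section~\ref{sec:tests}. By Pinsker's inequality, under the conditions on $d$ and $\gamma$ in (a), the total variation distance tends to zero if and only if $\mathsf S\to0$.

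When $M$ is bounded, which includes every dense kernel, the threshold depends on the eigenvalues alone.

\begin{corollary}[Spectral formula]\label{cor:spectral}
Let $d\ge(\log n)^{40}$, $1/n\le p\le1/2$ and $M=O(1)$. Define
\[
n_*=\min\Big\{|\tau_3|^{-2/3},\ \ \tau_4^{-1/2},\ \ \inf_{m\ge1}\frac{d\log(2m)}{w_{\le m}}\Big\}.
\]
Then $\TV(\PRGG,\PER)$ tends to $0$ if $n\ll n_*$, and to $1$ if $n\gg n_*$.
\end{corollary}

For polynomials of bounded degree the third term has order $d/\tau_2$. This recovers the formula of \cite{Luo}, which is proved there for all $d\ge2$. In general the third term can be much larger than $d/\tau_2$: a rapidly oscillating $\{0,1\}$-valued kernel has $\tau_2=1$, while $n_*$ is arbitrarily large.

For monotone kernels the answer is explicit at all densities. Let $I_0=I(A_{12};x_1,x_2)$.

\begin{corollary}[Monotone kernels]\label{cor:monotone}
Let $d\ge(\log n)^{40}$, $1/n\le p\le1/2$, and let $K$ be nondecreasing. Then
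\[
\TV(\PRGG,\PER)\to\begin{cases}1&\text{if }d\ll(nw_1)^3\text{ or }d\ll nI_0/\log n,\\ 0&\text{if }d\gg(nw_1)^3\text{ and }d\gg nI_0\log^3n.\end{cases}
\]
\end{corollary}

The hard kernel has $w_1\asymp I_0=h(p)$; our $w_1$ is the quantity $\zeta^2$ of \cite{DMSWXa}. So the threshold $d\asymp(nh(p))^3$ follows whenever $np\ge(\log n)^{14}$, a range that contains those of \cite{DMSWXa,DMSWXb}.

The noisy kernel $K=(1-q)p+q\mathbf 1\{t\ge t_p\}$ of Liu and R\'acz \cite{LR} has $w_1\asymp q^2h(p)$ and $I_0\asymp pq\log(1+q/p)$. For fixed $p$ its threshold is therefore $d\asymp n^3q^6$, as long as $n^3q^6\gg(\log n)^{40}$. This shows that the triangle test analyzed in \cite{LR} is optimal. For $p=n^{-1/2}$ and $q=n^{-1/4}$, however, the threshold is $d=n^{1/4+o(1)}$, although $\mathsf S\to0$ for all $d\ge(\log n)^{40}$. Thus the original spectral conjecture fails even for monotone kernels.

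Two regions are left open: dimensions $d<(\log n)^{40}$, and the window $c/\min\{M,\log^3n\}<n\gamma<10$. They are discussed in Section~\ref{sec:conclusion}.

\subsection{Notations}
Throughout, $\ell=\log n$ and $n$ is large. The letter $C$ denotes a universal constant, which may change from line to line and does not depend on the constant $c$ of Theorem~\ref{thm:main}. Integrals over $\Sph$ use the uniform probability measure. We write $f(x,y)$ for $f(\ip xy)$. Inside an expectation, $t$ is the inner product of two independent uniform points unless stated otherwise. For a vector-valued function $F$ of latent points, $|F|$ is the Euclidean norm, $\|F\|_q=(\E|F|^q)^{1/q}$, and $\|F\|_*$ is the sum of the sup norms of the coordinates. Let $\psi(r)=r\log r-r+1$.

Put $Y_{ij}=(A_{ij}-p)/\sqrt{p(1-p)}$. The likelihood ratio of one edge given its endpoints is $1+Y_{ij}\kappa(x_i,x_j)\in[0,n]$. Also $|\kappa|,|Y_{ij}|\le\sqrt n$, $\E\kappa(t)=0$ and $\sum_m w_m=\E\kappa(t)^2\le1$. Define
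\[
\kappa_S(y)=\prod_{i\in S}\kappa(y,x_i),\qquad
\eta_k(x_1,\dots,x_k)=\int\kappa_{[k]}(y)\dd y,\qquad
\Phi(H)=\E\prod_{ij\in E(H)}\kappa(x_i,x_j).
\]
The $\eta_k$ are the local interaction functions of \cite{DMSWXa}, and $\Phi(H)$ is the Fourier coefficient of $\PRGG$ at the graph $H$. The complete graph on $k$ vertices is $\mathsf K_k$.

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:proof}

The hypotheses of Theorem~\ref{thm:main}(a) are in force in Sections~\ref{sec:proof} and~\ref{sec:posterior} and in Appendix~\ref{app:local}. Set
\[
\delta=n\sqrt{\tau_4}+1/\ell,\qquad k_0=\lceil\ell\rceil,\qquad D=\lceil\ell^4\rceil .
\]
By the choice of $c$, we may take $\delta$ smaller than any given universal constant. The argument has four parts.
\begin{itemize}
\item Section~\ref{sec:KL} reduces the KL divergence to posterior moments of interaction functions of at most $D$ points.
\item Section~\ref{sec:local} shows that when a vertex is integrated out, each new neighbor contributes a factor $\delta/n$, while all possible edges to old vertices together cost only a factor $2$.
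\item Section~\ref{sec:cavity} gives a cavity inequality, which removes one vertex from the posterior.
\item Section~\ref{sec:complete} iterates this inequality and bounds the connected graphs that remain.
\end{itemize}

\subsection{KL expansion}\label{sec:KL}
For $W\subseteq[n]$, let $G_W$ be the induced subgraph. For a function $F$ of the points in $W$, put
\[
\Post_W(F)=\E\big|\E[F\mid G_W]\big|^2\le\|F\|_2^2 .
\]
Fix $v\in W$. Let $\Prob'$ be the law of $(x_W,G_W)$ after the edges at $v$ are replaced by independent $\Bern(p)$ variables. The true law has density $\Pi_{x_v}$ with respect to $\Prob'$, where
\[
\Pi_y=\prod_{i\in W\setminus v}\big(1+Y_{vi}\kappa(y,x_i)\big)=\sum_{S\subseteq W\setminus v}Y_S\,\kappa_S(y),\qquad Y_S=\prod_{i\in S}Y_{vi}.
\]
Let $L=\E'[\Pi_{x_v}\mid G_W]$ and $\Delta_{|W|}=\E'\psi(L)$. This is the KL divergence between the two laws of $G_W$. By data processing, $\Delta_m$ is nondecreasing in $m$. As in \cite{BBN,LMSY,MWX}, the chain rule gives
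\begin{equation}\label{eq:chain}
\KL(\PRGG\|\PER)=\sum_{m\le n}\Delta_m\le n\Delta,\qquad\text{where }\Delta:=\Delta_n .
\end{equation}
The next result lets us discard large sets $S$. It is proved in Section~\ref{sec:trunc}.

\begin{proposition}\label{prop:trunc}
Let $m\le n$. Let $x_1,\dots,x_m$ be uniform points and $Y_1,\dots,Y_m$ standardized $\Bern(p)$ variables, all independent. For every measurable $g:\Sph\to[-1,1]$,
\[
\E\Big|\sum_{S\subseteq[m],\ |S|>D}Y_S\int g(y)\kappa_S(y)\dd y\Big|\le e^{-\ell^4/4}.
\]
\end{proposition}

Take $W=[n]$ and $v=n$. Write $L-1=L^\le+L^>$, where the two parts collect the terms with $1\le|S|\le D$ and with $|S|>D$. For $0\le r\le n^n$ we have $\psi(r)\le\min\{(r-1)^2,n\ell|r-1|\}$. Hence $\psi(L)\le4(L^\le)^2+2n\ell|L^>|$. Under $\Prob'$ the $Y_S$ are orthonormal and independent of $G_{[n-1]}$. Since $\eta_1=0$, Proposition~\ref{prop:trunc} yields
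\begin{equation}\label{eq:first}
\Delta\le4\sum_{S\subseteq[n-1],\ 2\le|S|\le D}\Post_{[n-1]}\big(\eta_{|S|}(x_S)\big)+e^{-\ell^4/5}.
\end{equation}

\subsection{Estimates on local interactions}\label{sec:local}
Let $F=F(x_B)$ be vector-valued, let $v\in B$, and let $S$ be disjoint from $B$. Define
\[
\cT_{v,S}F=\Big(\int F(x_B)\,\kappa_{S\cup J}(x_v)\dd x_v\Big)_{J\subseteq B\setminus v}.
\]
This is a vector-valued function of the points in $(B\setminus v)\cup S$. It is obtained by joining $v$ to the new vertices $S$ and to any set $J$ of old vertices, and then integrating out $x_v$. Call $F$ \emph{tame} if it is invariant under simultaneous orthogonal transformations of its arguments, $|B|\le k_0$, and $\|F\|_*\le e^{\ell^4/100}$. The next two propositions are proved in Appendix~\ref{app:local}.

\begin{proposition}\label{prop:step}
There is a universal $C_0\ge1$ with the following property. Let $q\in\{2,4\}$, and let $F$ be tame with $\|F\|_q^2\le a$, where $a\ge e^{-\ell^4}$. If $|S|=j\le D$, then
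\[
\|\cT_{v,S}F\|_q^2\le2a\,j!\,(C_0\delta/n)^j .
\]
\end{proposition}

\begin{proposition}\label{prop:clique}
We have $\sum_{k=4}^{k_0}(16n)^k\,\Phi(\mathsf K_k)^2\le C\delta^4$.
\end{proposition}

We apply Proposition~\ref{prop:step} along a graph search. Start with a set $B_0\subseteq[n]$ of \emph{active} vertices. At step $i$, pick $v_i\in B_{i-1}$ by a fixed deterministic rule, choose a set $S_i$ of vertices not seen before, and put $B_i=(B_{i-1}\setminus v_i)\cup S_i$. We call $\pi=(S_1,\dots,S_u)$ a \emph{history} if all $|S_i|\le D$ and at most $k_0$ vertices are seen before the last step. Let $V(\pi)=B_0\cup S_1\cup\dots\cup S_u$, so that $u\le|V(\pi)|$. For $F=F(x_{B_0})$, put
\[
F_\pi=\cT_{v_u,S_u}\cdots\cT_{v_1,S_1}F,\qquad\omega(\pi)=\prod_{i=1}^u2\,|S_i|!\,(C_0\delta/n)^{|S_i|}.
\]
A coordinate of $F_\pi$ is specified by a coordinate $f$ of $F$ and sets $J_1,\dots,J_u$. If $H$ is the graph that joins each $v_i$ to $S_i\cup J_i$, this coordinate equals
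\begin{equation}\label{eq:coord}
\int f\prod_{ij\in E(H)}\kappa(x_i,x_j)\dd x_{v_1}\cdots\dd x_{v_u}.
\end{equation}
Conversely, running the search in $H$ recovers all the sets $S_i$ and $J_i$.

\begin{lemma}\label{lem:history}
Let $q\in\{2,4\}$. Let $F$ be tame with $\|F\|_*\le e^{O(\ell^3)}$ and $\|F\|_q^2\le a$, where $a\ge e^{-O(\ell^3)}$. Then $\|F_\pi\|_q^2\le a\,\omega(\pi)$ for every history $\pi$. If $|V(\pi)|\le k_0$, then $F_\pi$ is tame and $\|F_\pi\|_*\le e^{O(\ell^3)}$. Moreover, for any set $V'$ of $s$ vertices,
\begin{equation}\label{eq:count}
\sum_{\pi:\ S_1\cup\dots\cup S_u=V'}\omega(\pi)\le C^{|B_0|+s}\,s!\,(\delta/n)^s .
\end{equation}
\end{lemma}

\begin{proof}
As long as at most $k_0$ vertices have been seen, there have been at most $k_0$ steps, and each has multiplied $\|\cdot\|_*$ by at most $(2\sqrt n)^{k_0}$. The weight so far is at least $e^{-O(\ell^2)}$. So Proposition~\ref{prop:step} applies at every step.

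For \eqref{eq:count}, note that $u\le|B_0|+s$. For each $u$ there are at most $2^{s+u}$ size sequences $(j_1,\dots,j_u)$ with sum $s$. Each is realized by at most $s!/\prod_i j_i!$ histories.
\end{proof}

\subsection{A cavity inequality for posterior moments}\label{sec:cavity}

\begin{proposition}\label{prop:cavity}
Let $v\in B\subseteq W\subseteq[n]$ with $|W|\ge n-k_0$, and let $F=F(x_B)$ be tame. Then
\[
\Post_W(F)\le8\sum_{\substack{S\subseteq W\setminus B\\|S|\le D}}\Post_{W\setminus v}(\cT_{v,S}F)+4\|F\|_4^2\Big(\Delta+\sqrt{|B|\Delta/n}\Big)+e^{-\ell^4/5}.
\]
\end{proposition}

The proof is in Section~\ref{sec:cavityproof}. The middle term accounts for the event that the denominator in Bayes' rule is small. The idea of controlling this event by $\Delta$ itself, and so obtaining a self-bounding inequality, is due to \cite{DMSWXb}.

\subsection{Completing the proof of Theorem~\ref{thm:main}(a)}\label{sec:complete}
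Let
\[
\Sigma_k=\sum_H16^{|V(H)|}\,\Phi(H)^2,
\]
where $H$ ranges over the connected subgraphs of $\mathsf K_n$ with $2\le|V(H)|\le k$.

\begin{lemma}\label{lem:global}
We have $n\Delta\le2\Sigma_{k_0}+C\delta^4$.
\end{lemma}

\begin{proof}
Consider the histories with $B_0=\{n\}$, the rule $v_i=\min B_{i-1}$, and $|S_1|\ge2$. Start from the constant function $F=1$, and attach to $\pi$ the quantity $\Post_{[n]\setminus\{v_1,\dots,v_u\}}(F_\pi)$. By Lemma~\ref{lem:history} this is at most $\|F_\pi\|_4^2\le\omega(\pi)$. Call $\pi$ \emph{large} if $|V(\pi)|>k_0$. Otherwise call it \emph{closed} if no vertex is active at its end, and \emph{open} if some vertex is.

The sum in \eqref{eq:first} runs over the histories of length one. Proposition~\ref{prop:cavity} replaces an open history by its one-step extensions. We apply it until no open history is left, which takes at most $k_0$ rounds. Each history appears once, with coefficient $4\cdot8^{u-1}\le8^{|V(\pi)|}$. There are $e^{O(\ell^2)}$ open histories, so the additive errors total at most $n^{-3}$. Therefore
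\begin{align*}
\Delta\le{}&\sum_{\pi\text{ closed}}8^{|V(\pi)|}|F_\pi|^2+\sum_{\pi\text{ large}}8^{|V(\pi)|}\omega(\pi)\\
&+4\sum_{\pi\text{ open}}8^{|V(\pi)|}\omega(\pi)\Big(\Delta+\sqrt{|V(\pi)|\Delta/n}\Big)+n^{-3}.
\end{align*}

For closed $\pi$, by \eqref{eq:coord}, the coordinates of $F_\pi$ are numbers $\Phi(H)$ with $H$ connected and containing the vertex $n$. No graph occurs twice. By symmetry among the vertices, and since $k8^k\le16^k$, the first sum is at most $\Sigma_{k_0}/n$.

All our histories have $|V(\pi)|\ge3$. By \eqref{eq:count}, those with $|V(\pi)|=k$ have total weight at most $(C\delta)^{k-1}$. For small $\delta$, the second sum is thus at most $n^{-3}$, and the third term is at most $C\delta^2(\Delta+\sqrt{\Delta/n})$. We obtain
\[
n\Delta\le\Sigma_{k_0}+C\delta^2\big(n\Delta+\sqrt{n\Delta}\big)+2n^{-2}\le\Sigma_{k_0}+\tfrac12n\Delta+C\delta^4 .
\]
Since $\Delta$ is finite, the lemma follows.
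\end{proof}

A search from one root gains $\delta/n$ at every vertex except the root, and so it bounds $\Sigma_{k_0}$ only by $O(n)$. To recover the missing factor $1/n$, we search from both sides of a vertex cut. Each vertex of the cut is then discovered twice.

\begin{lemma}\label{lem:graphs}
We have $\Sigma_{k_0}\le C(n^3\tau_3^2+\delta^4)$.
\end{lemma}

\begin{proof}
We divide the connected graphs into three classes.

\paragraph{Complete graphs.} Here $\Phi(\mathsf K_2)=0$ and $\Phi(\mathsf K_3)=\tau_3$. By Proposition~\ref{prop:clique}, this class contributes at most $C(n^3\tau_3^2+\delta^4)$.

\paragraph{Incomplete graphs without a cut vertex.} Let $H$ be such a graph, with $k\le k_0$ vertices. Let $B$ be a vertex cut of minimum size $b$, so $b\ge2$. Let $U_1,U_2$ be two components of $H-B$, and let $U_3$ be the union of the others, possibly empty. Write $u_i=|U_i|$, so that $k=b+u_1+u_2+u_3\ge4$. By minimality, every vertex of $B$ has a neighbor in $U_1$ and a neighbor in $U_2$.

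Fix $(B,U_1,U_2,U_3)$. For $i=1,2$, search $H$ from $\min U_i$, always picking the smallest active vertex of $U_i$. The resulting history $\pi_i$ integrates out $U_i$, uses exactly the edges that meet $U_i$, discovers $u_i+b-1$ vertices, and ends with active set $B$. Let $F^{(i)}$ be the result of applying $\pi_i$ to the constant $1$, and put $F=F^{(1)}\otimes F^{(2)}$. By Lemma~\ref{lem:history} with $q=4$,
\[
\|F\|_2^2\le\|F^{(1)}\|_4^2\,\|F^{(2)}\|_4^2\le\omega(\pi_1)\omega(\pi_2).
\]
Now search the graph induced on $B\cup U_3$, starting from $B_0=B$, until no vertex is active. This history $\pi_3$ discovers exactly $U_3$. Then $\Phi(H)$ is a coordinate of the constant vector $F_{\pi_3}$. Different graphs with the same three histories give different coordinates. By Lemma~\ref{lem:history} with $q=2$, the sum of $\Phi(H)^2$ over all graphs with the given $(B,U_1,U_2,U_3)$ is at most
\[
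\sum_{\pi_1,\pi_2,\pi_3}\omega(\pi_1)\omega(\pi_2)\omega(\pi_3)\le C^k\,(u_1+b)!\,(u_2+b)!\,u_3!\,(\delta/n)^{k+b-2}.
\]
There are at most $n^k/(b!\,u_1!\,u_2!\,u_3!)$ choices of the four sets with given sizes, and $(u_i+b)!\le2^ku_i!\,b!$. Summing over these choices gives at most
\[
C^k\,b!\,n^{2-b}\,\delta^{k+b-2}\le2(C\delta)^k,
\]
where we used $2\le b\le n$. There are at most $k^3$ choices of sizes. So this class contributes at most $\sum_{k\ge4}(C\delta)^k\le C\delta^4$.

\paragraph{Graphs with a cut vertex.} Such a graph is the union of two smaller connected graphs $H_1,H_2$ that share one vertex. By rotation invariance, $\Phi(H)=\Phi(H_1)\Phi(H_2)$. The graphs containing a given vertex contribute at most $k_0\Sigma_{k-1}/n$ to $\Sigma_{k-1}$. Hence this class contributes at most $k_0^2\Sigma_{k-1}^2/n$ to $\Sigma_k$.

\medskip
Altogether, $\Sigma_k\le\bar\Sigma+k_0^2\Sigma_{k-1}^2/n$ for $k\le k_0$, where $\bar\Sigma=C(n^3\tau_3^2+\delta^4)=O(1)$. Since $\Sigma_2=0$, induction gives $\Sigma_k\le2\bar\Sigma$.
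\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Combine \eqref{eq:chain} with Lemmas~\ref{lem:global} and~\ref{lem:graphs}, and use $\delta^4\le8n^4\tau_4^2+8\ell^{-4}$.
\end{proof}

\section{Analysis of the posterior}\label{sec:posterior}

\subsection{Removing one vertex}\label{sec:cavityproof}

\begin{proof}[Proof of Proposition~\ref{prop:cavity}]
We use the notation of Section~\ref{sec:KL}. Bayes' rule gives $\E[F\mid G_W]=\cN/L$, where $\cN=\E'[F\,\Pi_{x_v}\mid G_W]$. Let $\mathcal E=\{L<1/2\}$. By Jensen's inequality on $\mathcal E$,
\begin{equation}\label{eq:split}
\Post_W(F)\le\E'\big[|\cN|^2/L;\ \mathcal E^c\big]+\E\big[|F|^2;\ \mathcal E\big].
\end{equation}

\paragraph{The first term.} Put $g(x_v)=F(x_B)\prod_{i\in B\setminus v}(1+Y_{vi}\kappa(x_v,x_i))$. Then
\[
\int F\,\Pi_{x_v}\dd x_v=\sum_{S\subseteq W\setminus B}Y_S\int g(y)\kappa_S(y)\dd y.
\]
Split $\cN=\cN^\le+\cN^>$ according to whether $|S|\le D$. Condition on $(x_i,Y_{vi})_{i\in B\setminus v}$ and apply Proposition~\ref{prop:trunc} to each coordinate of $g$. This gives $\E'|\cN^>|\le n^{k_0}\|F\|_*e^{-\ell^4/4}$. Expanding the product in $g$ and using the orthonormality of the $Y_{S\cup J}$ gives
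\[
\E'|\cN^\le|^2=\sum_{|S|\le D}\Post_{W\setminus v}(\cT_{v,S}F).
\]
Now $|\cN|\le\|F\|_*L$, and $|\cN|\le2\max\{|\cN^\le|,|\cN^>|\}$. So on $\mathcal E^c$,
\[
|\cN|^2/L\le8|\cN^\le|^2+2\|F\|_*|\cN^>|.
\]
Taking expectations gives the first and last terms in the proposition.

\paragraph{The second term.} Let $\beta=\Prob(\mathcal E)$. Then
\[
\beta=\E'[L;\mathcal E]\le\tfrac12\Prob'(\mathcal E)\le\frac{\E'\psi(L)}{2\psi(1/2)}\le4\Delta .
\]
Let $f(x_B)=\Prob(\mathcal E\mid x_B)$. By rotation invariance, $\Prob(\mathcal E\mid x_v)=\beta$. Choose $s\ge n/(2|B|)$ disjoint subsets $B^1,\dots,B^s$ of $W\setminus v$, each of size $|B|-1$. The variable $\Prob(\mathcal E\mid x_v,x_{B^i})-\beta$ is the projection of $\mathbf 1_{\mathcal E}$ onto the functions of $(x_v,x_{B^i})$ that are centered given $x_v$. These $s$ subspaces are orthogonal. Since $\mathcal E$ is invariant under permutations of $W\setminus v$, each projection has squared norm $\Var f$. Bessel's inequality gives $s\Var f\le\beta$. Therefore
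\[
\E\big[|F|^2;\mathcal E\big]=\E\big[|F|^2f\big]\le\|F\|_4^2\,\|f\|_2\le\|F\|_4^2\big(\beta+\sqrt{2|B|\beta/n}\big).
\]
Substituting into \eqref{eq:split} finishes the proof.
\end{proof}

\subsection{Truncating the likelihood of a neighborhood}\label{sec:trunc}

We first collect some facts about the sphere; see \cite[Chapter 2]{AH}. Let $P_m$ be the Gegenbauer polynomial normalized by $P_m(1)=1$. Then $|P_m|\le1$, $\E P_m(t)^2=1/N_m$, and
\[
\kappa=\sum_{m\ge1}\lambda_mN_mP_m\quad\text{in }L^2,\qquad\eta_2(x,y)=\sum_{m\ge1}w_mP_m(\ip xy).
\]
Laplace's formula states that, for fixed $t$, $P_m(t)=\E(t+\mathrm i\sqrt{1-t^2}\,z)^m$, where $z$ is a coordinate of a uniform point of $\mathbb S^{d-2}$. Write $\xi(t)=\log\frac1{1-t^2}\ge t^2$ and $\rho=(t^2+(1-t^2)z^2)^{1/2}$. It follows that
\begin{equation}\label{eq:laplace}
|P_m(t)|\le\E_z\rho^m,\qquad\xi(\rho)=\xi(t)+\xi(z).
\end{equation}
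For random $t$, the law $\mathrm{Beta}(\frac{d-1}2,\frac12)$ of $1-t^2$ stochastically dominates $\mathrm{Beta}(\frac{d-1}2,1)$, because the ratio of the densities is increasing. The same argument applies to $z$. Hence
\begin{equation}\label{eq:tail}
\Prob(\xi(t)\ge s)\le e^{-(d-1)s/2},\qquad\Prob(\xi(z)\ge s)\le e^{-(d-2)s/2}.
\end{equation}
Suppose that $w_{\le m}\le a\log(2m)$ for all $m$. Summation by parts, with $\log(2m)\le C\sum_{j\le m/2}1/j$ for $m\ge2$, gives
\begin{equation}\label{eq:abel}
\sum_{m\ge2}w_m\rho^m\le(1-\rho)\sum_{m\ge2}w_{\le m}\rho^m\le Ca\sum_{j\ge1}\frac{\rho^{2j}}j=Ca\,\xi(\rho).
\end{equation}
Beckner's hypercontractive inequality \cite{Beckner} implies that every polynomial $\varphi$ of degree at most $m$ on the sphere satisfies
\begin{equation}\label{eq:hyper}
\|\varphi\|_s\le(s-1)^{m/2}\|\varphi\|_2\qquad(s\ge2).
\end{equation}

The Markov kernel $x\mapsto x^\epsilon$ is symmetric, with eigenvalues $c_m=\E P_m(\ip x{x^\epsilon})$. Markov's inequality for polynomials gives $|P_m'|\le m^2$ on $[-1,1]$, so $c_m\ge1-m^2\epsilon$. We have $\Prob(A_{12}=1\mid x_1^\epsilon,x_2^\epsilon)=K_\epsilon(x_1^\epsilon,x_2^\epsilon)$, where $K_\epsilon$ is obtained from $K$ by multiplying its degree-$m$ part by $c_m^2$. Thus $I_\epsilon=\E\KL(\Bern(K_\epsilon(t))\|\Bern(p))$.

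\begin{lemma}\label{lem:weights}
For every kernel with $1/n\le p\le1/2$ and every $m\ge1$,
\[
w_{\le m}\le C\gamma d\log(2m)\min\{M,(2\ell)^m\}.
\]
In particular, $w_{\le m}\le\gamma d\,(C\ell)^m$.
\end{lemma}

\begin{proof}
Take $\epsilon=1/(2m^2)$. Then $c_j\ge1/2$ for $j\le m$, and $I_\epsilon\le2\gamma d\log(2m)$. Let $\varphi$ be the projection of $K_\epsilon-p$ onto the polynomials of degree at most $m$, scaled so that $\E\varphi^2=1$. We use $\KL(\Bern(a)\|\Bern(p))\ge(\sqrt a-\sqrt p)^2\ge\frac{(a-p)^2}{2(a+p)}$ and Cauchy--Schwarz to get
\[
\tfrac1{16}p(1-p)\,w_{\le m}\le\big(\E[(K_\epsilon-p)\varphi]\big)^2\le2I_\epsilon\,\E[(K_\epsilon+p)\varphi^2].
\]
Clearly $\E[K_\epsilon\varphi^2]\le Mp$. By H\"older's inequality and \eqref{eq:hyper}, also $\E[K_\epsilon\varphi^2]\le p^{1-1/\ell}\|\varphi\|_{2\ell}^2\le ep(2\ell)^m$.
\end{proof}

We prove Proposition~\ref{prop:trunc} by a truncated second moment bound at twice the sample size. In the rest of this section, $\mathbb Q$ is the law of $2n$ independent pairs $(x_i,A_i)$, with $x_i$ uniform and $A_i\sim\Bern(p)$ independent of $x_i$. Let $Y_i$ be the standardization of $A_i$. Put $\Pi_y=\prod_{i\le2n}(1+Y_i\kappa(y,x_i))$ and $\mathrm d\Prob_y=\Pi_y\,\mathrm d\mathbb Q$.

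\begin{lemma}\label{lem:second}
There are events $\mathcal A_y$, symmetric in the $2n$ pairs, such that $\Prob_y(\mathcal A_y^c)\le e^{-\ell^6}$ and $\E_{\mathbb Q}\big(\int\Pi_y\mathbf 1_{\mathcal A_y}\dd y\big)^2\le C$.
\end{lemma}

\begin{proof}
If $n\gamma\le c/M$, put $t_0=1$. Otherwise $n\gamma\le c/\ell^3$, and we put $t_0=c_1/\ell$ for a small universal constant $c_1$, chosen before $c$. Define
\[
\mathcal A_y=\Big\{\int_{|\ip y{y'}|>t_0}\Pi_{y'}\dd y'\le1\Big\}.
\]

\paragraph{The second moment.} Since $\E_{\mathbb Q}[\Pi_y\Pi_{y'}]=(1+\eta_2(y,y'))^{2n}$, the second moment is at most $1+\E[e^{2n\eta_2(t)};|t|\le t_0]$. By \eqref{eq:tail}, it suffices to show that
\begin{equation}\label{eq:near}
2n\,\eta_2(t)\le C+d\,\xi(t)/4\qquad\text{for }|t|\le t_0 .
\end{equation}
We have $\tau_4=\sum_m w_m^2/N_m$, $N_1=d$ and $N_2\le d^2$. Hence
\begin{equation}\label{eq:w12}
nw_1\le\delta\sqrt d,\qquad nw_2\le\delta d .
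\end{equation}
The term $m=1$ of $2n\eta_2(t)$ is therefore at most $2\sqrt d\,|t|\le8+d\,\xi(t)/8$. By \eqref{eq:laplace}, the remaining terms sum to at most $2n\,\E_z\sum_{m\ge2}w_m\rho^m$.

If $t_0=1$, then Lemma~\ref{lem:weights} and \eqref{eq:abel} bound the inner sum by $C\gamma Md\,\xi(\rho)$. If $t_0=c_1/\ell$ and $|z|\le t_0$, then $\rho\le2t_0$, and Lemma~\ref{lem:weights} bounds it by $\gamma d\sum_{m\ge2}(C\ell\rho)^m\le C\gamma\ell^2d\,\xi(\rho)$. The event $|z|>t_0$ has probability at most $1/n$, and on it the inner sum is at most $1$. In both cases the remaining terms total at most $Cc\,d\,\E_z\xi(\rho)+2\le Cc\,(d\,\xi(t)+3)+2$. This proves \eqref{eq:near} for small $c$.

\paragraph{The probability of $\mathcal A_y^c$.} We may assume $t_0=c_1/\ell$. Fix $y$. For integers $k\ge1$, let
\[
\Omega_k=\big\{y':|\ip y{y'}|>t_0,\ k-1\le\xi(\ip y{y'})<k\big\},\qquad R_k=kdt_0^2/20.
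\]
By \eqref{eq:tail}, $\Omega_k$ has measure at most $e^{-3R_k}$.

Fix $k$ and put $\epsilon=n^{-6}e^{-2k}$. We compare $\Pi_{y'}$ with a blurred version of $\Pi_y$. Let $\tilde x_i=(x_i^\epsilon)^\epsilon$, so that $\Prob_y(A_i=1\mid\tilde x_i)=K_\epsilon(y,\tilde x_i)$. For $s\in[0,1]$, write $s^{[1]}=s$ and $s^{[0]}=1-s$. Define
\[
r_i=\frac{K_\epsilon(y,\tilde x_i)^{[A_i]}}{p^{[A_i]}},\qquad\Pi^*=\prod_{i\le2n}\Big(r_i+\frac1{2n}\Big).
\]

First we bound $\Pi^*$. Let $\theta=1/\ell$. Comparing second derivatives shows that $r^{1+\theta}-1-(1+\theta)(r-1)\le6\theta\psi(r)$ on $[0,n]$. Hence $\E_yr_i^\theta=\E_{\mathbb Q}r_i^{1+\theta}\le1+6\theta I_\epsilon$. Also $\E_yr_i^{\theta-1}=\E_{\mathbb Q}r_i^\theta\le1$. By concavity of $r\mapsto r^\theta$,
\[
\E_y(\Pi^*)^\theta\le\exp\big(\theta(12nI_\epsilon+1)\big).
\]
Now $nI_\epsilon\le n\gamma d(6\ell+2k)\le8ckd/\ell^2$. For small $c$ this gives $12nI_\epsilon+1\le R_k/2$, and so
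\begin{equation}\label{eq:blur}
\Prob_y(\Pi^*\ge e^{R_k})\le e^{-R_k/(2\ell)}.
\end{equation}

Next let $y'\in\Omega_k$ and $t=\ip y{y'}$. Let $\bar K(x)$ be the average of $K(y'',x)$ over the points $y''$ with $\ip y{y''}=t$. This function is obtained from $K(y,\cdot)$ by multiplying its degree-$m$ part by $P_m(t)$. By invariance under the rotations that fix $y$, we have $\E_y[\Pi_{y'}/\Pi^*]=\Theta^{2n}$, where
\[
\Theta=\sum_{a\in\{0,1\}}\E\,\frac{K(y,x)^{[a]}\,\bar K(x)^{[a]}}{K_\epsilon(y,\tilde x)^{[a]}+p^{[a]}/(2n)} .
\]
If $\bar K(x)$ is replaced by $\bar K(\tilde x)$, then conditioning on $\tilde x$ shows that this sum is at most $1$. Thus $\Theta\le1+4n^2\,\E|\bar K(x)-\bar K(\tilde x)|$. By \eqref{eq:laplace} and \eqref{eq:tail}, $m|P_m(t)|\le\E_z(1-\rho)^{-1}\le Ce^{\xi(t)}\le Ce^k$. Therefore
\[
\E\big(\bar K(x)-\bar K(\tilde x)\big)^2=2p(1-p)\sum_m w_mP_m(t)^2(1-c_m^2)\le C\epsilon e^{2k}=Cn^{-6}.
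\]
It follows that $\E_y[\Pi_{y'}/\Pi^*]\le(1+C/n)^{2n}\le C$.

By Markov's inequality, $\int_{\Omega_k}\Pi_{y'}\dd y'\le e^{-2R_k}\Pi^*$ except with probability $Ce^{-R_k}$. Together with \eqref{eq:blur}, this shows that $\int_{\Omega_k}\Pi_{y'}\dd y'\le e^{-R_k}$ except with probability $Ce^{-R_k/(2\ell)}$. Since $R_k\ge k\ell^{37}$, summing over $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trunc}]
Let $Z=\int g(y)\Pi_y\dd y$. In the Hoeffding decomposition with respect to the $2n$ pairs under $\mathbb Q$, the component of $Z$ indexed by $S$ is $Y_S\int g\kappa_S$. Let $\mathcal P$ be the projection onto the components with $S\subseteq[m]$ and $|S|>D$. We must bound $\|\mathcal PZ\|_1$.

Write $Z=Z'+Z''$ with $Z'=\int g(y)\Pi_y\mathbf 1_{\mathcal A_y}\dd y$. Lemma~\ref{lem:second} gives $\|Z'\|_2\le C$ and $\|Z''\|_1\le e^{-\ell^6}$. Since $Z'$ is symmetric and $\binom mj/\binom{2n}j\le2^{-j}$, we have $\|\mathcal PZ'\|_2\le C2^{-D/2}$. The projection onto a single component $S$ has norm at most $2^{|S|}$ on $L^1$. The operator $\mathcal P$ is a conditional expectation minus the projections with $S\subseteq[m]$ and $|S|\le D$, so its norm on $L^1$ is at most $e^{2\ell^5}$. Hence $\|\mathcal PZ\|_1\le C2^{-D/2}+e^{2\ell^5-\ell^6}\le e^{-\ell^4/4}$.
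\end{proof}

\section{The three tests and the corollaries}\label{sec:tests}

\subsection{Proof of Theorem~\ref{thm:main}(b)}
Signed triangles were introduced in \cite{BDER}, and signed four-cycles are used in \cite{BB,Luo,HL}. The third test is a likelihood version of the search over a finite partition in \cite{Luo}. Here we check that all three work without any regularity of $K$.

\paragraph{Cycle counts.} For $k=3,4$, let $Z_k=n^{-k/2}\sum_\Gamma Y_\Gamma$, where $\Gamma$ ranges over the $k$-cycles of $\mathsf K_n$ and $Y_\Gamma=\prod_{e\in\Gamma}Y_e$. Put $s_k=n^{k/2}|\tau_k|$, so that $\mathsf S=s_3^2+s_4^2$. Under $\PER$, $Z_k$ has mean zero and variance at most $1$. Under $\PRGG$, $|\E Z_k|\asymp s_k$.

Suppose the vertex sets of two cycles meet in $J$. The two products are then independent given the $\sigma$-field $\mathcal F_J$ generated by the points and edges inside $J$. If $|J|\le1$, then $\E[Y_\Gamma\mid\mathcal F_J]$ is constant. Hence
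\[
\Var Z_k\le C\sum_{j=2}^kn^{k-j}v_j,\qquad v_j=\max_{J\subseteq V(\Gamma),\ |J|=j}\E\big[\E[Y_\Gamma\mid\mathcal F_J]^2\big].
\]
We have $Y_e^2=1+bY_e\le n$ with $b=(1-2p)/\sqrt{p(1-p)}\in[0,\sqrt n]$. Also $|\eta_2|\le1$, $\E\eta_2^2=\tau_4$ and $\tau_6\le\tau_4^{3/2}$. For triangles these facts give $v_2\le n\tau_4$ and $v_3=1+b^3\tau_3$. For four-cycles they give
\[
v_2\le\max\{n\tau_6,\tau_4\},\qquad v_3=\E[(1+b^2\eta_2)\eta_2^2]\le2n\tau_4,\qquad v_4=1+b^4\tau_4 .
\]
So under $\PRGG$,
\[
\Var Z_3\le C(1+s_3+s_4),\qquad\Var Z_4\le C(1+s_4^{3/2}).
\]
By Chebyshev's inequality, $Z_4$ separates the two laws if $s_4\to\infty$, and $Z_3$ separates them if $s_3\to\infty$ while $s_4$ is bounded. Passing to subsequences, $\mathsf S\to\infty$ implies $\TV\to1$.

If $\TV\to0$, then $\mathsf S$ must be bounded. So $Z_3$ and $Z_4$ have bounded second moments under both laws. By Cauchy--Schwarz their means under the two laws differ by $O(\sqrt{\TV})$, and thus $\mathsf S\to0$.

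\paragraph{Search at resolution $\epsilon$.} Suppose $n\gamma\ge10$. Choose $\epsilon\le1/2$ with $\mu:=\binom n2I_\epsilon\ge4nd\log(1/\epsilon)$. The sphere is covered by at most $(3/\sqrt{2\epsilon})^d\le\epsilon^{-2d}$ caps $\{z:\ip zx\ge1-\epsilon\}$, so each such cap has measure at least $\epsilon^{2d}$.

Let $L_\epsilon(G)$ be the likelihood ratio of the RGG with kernel $K_\epsilon$ against $\PER$. Then $\PER(\log L_\epsilon\ge\mu/4)\le e^{-\mu/4}$. Under $\PRGG$, restrict the integral that defines $L_\epsilon$ to the caps around the true points, and apply Jensen's inequality. This gives
\[
\log L_\epsilon\ge-\frac\mu2+\sum_{i<j}\E[\log r_{ij}\mid x_i,x_j,A_{ij}],\qquad r_{ij}=\frac{K_\epsilon(x_i^\epsilon,x_j^\epsilon)^{[A_{ij}]}}{p^{[A_{ij}]}} .
\]
Each summand is a function of $(A_{ij},\ip{x_i}{x_j})$, so the summands are pairwise independent. Each has mean $I_\epsilon$. Each has second moment at most $C\ell I_\epsilon$, because $r\log^2r\le C\ell\,\psi(r)$ on $[0,n]$. Hence $\PRGG(\log L_\epsilon<\mu/4)\le C\ell/\mu$, which tends to zero since $\mu\ge n$. \qed

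\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
Let $\gamma_*=\sup_m w_{\le m}/(d\log(2m))$. By Theorem~\ref{thm:main}, it suffices to show $\gamma\asymp\gamma_*$. Lemma~\ref{lem:weights} gives $\gamma_*\le CM\gamma$.

For the reverse bound, let $t=\ip x{x^\epsilon}$. The cap has measure at least $\epsilon^{2d}$, so \eqref{eq:tail} gives $\Prob(\xi(t)\ge s)\le\epsilon^{-2d}e^{-(d-1)s/2}$. Hence $\E\xi(t)\le C\log(1/\epsilon)$. Bounding KL by $\chi^2$, and using \eqref{eq:laplace} and \eqref{eq:abel},
\[
I_\epsilon\le\sum_m w_mc_m^4\le w_1+\E\sum_{m\ge2}w_m\rho^m\le C\gamma_*d\,\big(1+\E\xi(\rho)\big)\le C\gamma_*d\log(1/\epsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Up to an additive constant and a null set, $K$ is a mixture of indicators $\mathbf 1\{t\ge s\}$, with total mass at most $1$. Fix $s$. Let $\alpha=\Prob(t\ge|s|)$ and $b_m=\sqrt{N_m}\,\E[P_m(t);t\ge s]$. Then $b_1\ge\alpha\sqrt d\,\E|t|\ge\alpha/C$. By H\"older's inequality and \eqref{eq:hyper}, $|b_m|\le\alpha^{1-1/\ell}\ell^{m/2}\le C\ell^{m/2}(\alpha+n^{-10})$ for $m\ge1$. Integrating over $s$ gives
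\[
\sqrt{w_m}\le C\ell^{m/2}(\sqrt{w_1}+n^{-9}).
\]
We have $N_m\ge(d/\ell)^m$ for $m\le\ell$, and $N_m\ge n^{10}$ for $m>\ell$. Hence
\[
\sum_{m\ge2}N_m|\lambda_m|^3=\sum_{m\ge2}\frac{w_m^{3/2}}{\sqrt{N_m}}=o\Big(\frac{w_1^{3/2}}{\sqrt d}\Big)+O(n^{-5}),
\]
while $N_1\lambda_1^3=w_1^{3/2}/\sqrt d$. Also $\tau_4\le(\sum_m N_m|\lambda_m|^3)^{4/3}$. So $\mathsf S\to0$ if $d\gg(nw_1)^3$, and $\mathsf S\to\infty$ if $d\ll(nw_1)^3$.

Data processing gives $\gamma\le2I_0/d$. Thus $d\gg nI_0\ell^3$ implies $n\gamma\ll\ell^{-3}$. Finally, suppose $d\ll nI_0/\ell$, so that $d\le n$, and take $\epsilon=n^{-5}$. The perturbations move an inner product by at most $2\sqrt{2\epsilon}$, and $t$ has density at most $C\sqrt d$. Since $K$ is monotone, $\E|K-K_\epsilon|\le C\sqrt{d\epsilon}\le Cn^{-2}$. Hence
\[
I_0-I_\epsilon=\E[h(K_\epsilon)-h(K)]\le h(\E|K-K_\epsilon|)\le1/n,
\]
and $n\gamma\ge(nI_0-1)/(5d\ell)\to\infty$. Theorem~\ref{thm:main} now gives both claims.
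\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\paragraph{Comparison of proof techniques.} The reduction of the KL divergence to posterior moments of the $\eta_k$ comes from \cite{MWX}. In \cite{DMSWXa} these moments are bounded by a transportation inequality and log-concavity, which needs $d>n$. The closest earlier argument is that of \cite{DMSWXb}. It treats the hard kernel by a self-bounding cavity recurrence on harmonic polynomials of bounded degree, and it omits the edges between the removed vertex and the other active vertices at a controlled cost.

For a general kernel those edges carry the cancellation in $\tau_3$, and a bounded degree no longer suffices. We therefore keep all such edges, as coordinates of one vector, and continue to logarithmic depth. The expansion then ends in the exact coefficients $\Phi(H)$. Graph expansions also appear in \cite{BB,BBfourier,Luo}, for specific kernels or for polynomials of bounded degree. The vertex cut argument of Lemma~\ref{lem:graphs} and the blurred likelihood of Lemma~\ref{lem:second} are what allow us to do without such structure.

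\paragraph{Possible extensions.} Sections~\ref{sec:proof} and~\ref{sec:cavityproof} use the sphere only through its transitive symmetry and through Propositions~\ref{prop:trunc}, \ref{prop:step} and~\ref{prop:clique}. The same KL bound therefore holds on any homogeneous latent space where these three estimates can be verified. In another direction, the third test is not computationally efficient. We do not know whether a polynomial-time test can succeed when $\mathsf S\to0$ and $n\gamma\to\infty$. The sparse noisy kernel is a natural case in which to study this.

\paragraph{Remaining challenges.} The assumption $d\ge(\log n)^{40}$ makes the inner products among $O(\log n)$ points nearly independent. We have not optimized the exponent, but this approach cannot reach bounded $d$. The factor $\log^3n$ for unbounded $M$ enters only through Lemma~\ref{lem:second}, where all latent points but one are revealed. We expect that it can be removed, perhaps by averaging over the posterior in that step as well. The critical value of $n\gamma$ is not known even for dense kernels.

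\appendix
\section{Proofs of Propositions~\ref{prop:step} and~\ref{prop:clique}}\label{app:local}

\subsection{The density of a small Gram matrix}
Take $k\le k_0+4$ independent uniform points, and let $T_{ij}=\sqrt d\,\ip{x_i}{x_j}$ for $i\neq j$. Let $\nu$ be the law of a single entry $T$. It satisfies $\E T^{2j}\le(2j-1)!!\le j^j$ and $\Prob(|T|>s)\le2e^{-s^2/2}$. In this appendix we regard $\kappa$ as a function of $T$. We call the set $\{\max_e|T_e|\le\ell^4\}$ the \emph{box}. Its complement has probability at most $k^2e^{-\ell^8/2}$, both under the true law and under the product measure $\nu^{\otimes\binom k2}$.

Let $E$ be the symmetric matrix with zero diagonal and entries $T_{ij}/\sqrt d$. The Gram matrix $I+E$ has density proportional to $\det(I+E)^{(d-k-1)/2}$ on the positive definite matrices with unit diagonal \cite[Section 7.6]{Anderson}. So on the box, its density with respect to the product measure is $a_ke^{\Lambda_k}$, where $a_k$ is a constant and
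\[
\Lambda_k=\frac{d-k-1}2\tr\log(I+E)-\frac{d-3}2\sum_{i<j}\log(1-E_{ij}^2).
\]
Let $1\le r\le d^{1/4}$, and allow complex entries with $|T_{ij}|\le r$. Then $\|E\|_{\mathrm{op}}\le kr/\sqrt d\le1/2$, so $\Lambda_k$ is holomorphic. Expand both logarithms in power series. The quadratic terms cancel up to $\frac{k-2}2\sum_{i<j}E_{ij}^2$, and we obtain
\begin{equation}\label{eq:Lambda}
|\Lambda_k|\le\frac1{\sqrt d}\sum_{i<j<l}|T_{ij}T_{jl}T_{il}|+\frac{Ck^4r^4}d .
\end{equation}
On the box this is $O(\ell^{15}/\sqrt d)=o(1)$. Both laws give the box mass $1-o(1)$, so $a_k=1+o(1)$. Thus, uniformly in $k$,
\begin{equation}\label{eq:indep}
a_ke^{\Lambda_k}=1+o(1)\quad\text{on the box.}
\end{equation}

\subsection{Integrating the kernel against a holomorphic function}
For $r\ge2\ell^4$, define
\[
b(r)=\sum_{j\ge0}r^{-j}\,\big|\E[\kappa(T)T^j;\ |T|\le\ell^4]\big| .
\]
Suppose $\Psi$ is holomorphic and bounded by $C$ on the polydisc of radius $r$ in $\mathbb C^s$. Cauchy's estimate bounds each Taylor coefficient of total degree $j$ by $Cr^{-j}$. Integrating term by term gives
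\begin{equation}\label{eq:cauchy}
\Big|\int_{[-\ell^4,\ell^4]^s}\Psi(T)\prod_{e=1}^s\kappa(T_e)\,\nu(\mathrm dT_e)\Big|\le C\,b(r)^s .
\end{equation}

\begin{lemma}\label{lem:b}
For $\alpha\in\{1/3,1/2\}$ and $1\le u\le2\ell^2$, we have $b(d^{\alpha/2}/u)\le Cu^2(\delta/n)^\alpha$.
\end{lemma}

\begin{proof}
Let $r=d^{\alpha/2}/u$, which is at least $2\ell^4$. The terms with $j>5\ell$ sum to at most $2^{1-5\ell}$. In each of the other terms, removing the restriction on $T$ costs at most $2\sqrt n\,e^{-\ell^8/4}$. Since $T^j$ has degree $j$, we have $|\E[\kappa(T)T^j]|\le w_{\le j}^{1/2}j^{j/2}\le w_{\le j}^\alpha j^{j/2}$. The term $j=0$ vanishes. Hence
\[
b(r)\le n^{-2}+\sum_{1\le j\le5\ell}w_{\le j}^\alpha\big(\sqrt j/r\big)^j .
\]
By \eqref{eq:w12}, the terms $j=1,2$ are at most $Cu^2(\delta/n)^\alpha$. For $j\ge3$, Lemma~\ref{lem:weights} gives $w_{\le j}\le(d/n)(C\ell)^j$. These terms therefore sum to at most
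\[
\Big(\frac dn\Big)^\alpha\sum_{j\ge3}\Big(\frac{C\ell^{\alpha+1/2}u}{d^{\alpha/2}}\Big)^j\le\frac{Cu^2}{n^\alpha}\cdot\frac{\ell^{3\alpha+7/2}}{d^{\alpha/2}}\le Cu^2\Big(\frac\delta n\Big)^\alpha .
\]
The last step uses $d\ge\ell^{40}$ and $\delta\ge1/\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clique}]
Take $r=d^{1/6}/k$. By \eqref{eq:Lambda}, $|\Lambda_k|\le2$ on the polydisc of radius $r$. Apply \eqref{eq:cauchy} and Lemma~\ref{lem:b} on the box, and use $|\kappa|\le\sqrt n$ outside it. This gives
\[
|\Phi(\mathsf K_k)|\le\big(Ck^2(\delta/n)^{1/3}\big)^{\binom k2}+e^{-\ell^8/3}.
\]
For $k=4$ we get $n^4\Phi(\mathsf K_4)^2\le C\delta^4$. For $5\le k\le k_0$ we have $k(k-1)\ge4k$, and so $(16n)^k\Phi(\mathsf K_k)^2\le(C\ell^8n^{-1/3})^k$. These terms sum to $o(\ell^{-4})=o(\delta^4)$.
\end{proof}

\begin{lemma}\label{lem:eta}
For $q\in\{2,4\}$ and $1\le j\le D$, we have $\E|\eta_q|^j\le(C\delta j/n)^{qj/2}$.
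\end{lemma}

\begin{proof}
Fix $y_1,\dots,y_q$ with Gram matrix in the box, and let $U=1+\max_{i\ne i'}\sqrt d\,|\ip{y_i}{y_{i'}}|$. Add a uniform point $x$. On the box, the $q$ variables $\sqrt d\,\ip x{y_i}$ have conditional density $a_{q+1}e^{\Lambda_{q+1}}/(a_qe^{\Lambda_q})$ with respect to $\nu^{\otimes q}$. Let these variables range over the polydisc of radius $r=d^{1/4}/\sqrt U$, and note that $r\ge U$. Every triangle in \eqref{eq:Lambda} contains a fixed entry, so its product is at most $r^2U=\sqrt d$. The conditional density is therefore bounded by $C$ on the polydisc. By \eqref{eq:cauchy} and Lemma~\ref{lem:b},
\[
|\eta_q(y_1,\dots,y_q)|\le Cb(r)^q+e^{-\ell^8/3}\le C\,U^q(\delta/n)^{q/2}.
\]
Finally $\E U^{qj}\le(Cj)^{qj/2}$. Gram matrices outside the box contribute at most $16n^{2D}e^{-\ell^8/2}$ to $\E|\eta_q|^j$, which is smaller than $(\delta/n)^{2D}$.
\end{proof}

\subsection{Integrating out one vertex}

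\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $B'=B\setminus v$. Write $F(y)$ for the value of $F$ at $x_v=y$, and define
\[
\mathcal K(y,y')=\sum_{J\subseteq B'}\kappa_J(y)\kappa_J(y')=\prod_{i\in B'}\big(1+\kappa(y,x_i)\kappa(y',x_i)\big).
\]
Each factor is the mean of a product of two edge likelihood ratios, so $\mathcal K\ge0$. By definition,
\[
|\cT_{v,S}F|^2=\iint\ip{F(y_1)}{F(y_2)}\,\mathcal K(y_1,y_2)\,\kappa_S(y_1)\kappa_S(y_2)\dd y_1\dd y_2 .
\]
Raise this to the power $q/2$ and average over $x_S$, which produces the factor $\eta_q(y_1,\dots,y_q)^j$. Next use $\prod_{i\le q}|F(y_i)|\le\frac1q\sum_{i\le q}|F(y_i)|^q$. By symmetry the $q$ resulting terms are equal. Hence
\begin{equation}\label{eq:schur}
\|\cT_{v,S}F\|_q^q\le\E\Big[|F(y_1)|^q\,|\eta_q(y_1,\dots,y_q)|^j\prod_{i=1}^{q/2}\mathcal K(y_{2i-1},y_{2i})\Big].
\end{equation}

The integrand is a nonnegative function of the Gram matrix of $(y_1,\dots,y_q,x_{B'})$, and it is at most $e^{O(\ell^5)}$. So the complement of the box contributes at most $e^{-\ell^8/3}$. On the box, \eqref{eq:indep} lets us pass to the product measure at the cost of a factor $1+o(1)$.

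The entries that join $y_{2i}$ to $B'$ occur only in $\mathcal K(y_{2i-1},y_{2i})$. We drop the box constraint on these entries and integrate them out. Since $\E\kappa(T)=0$, each factor $\mathcal K$ becomes $1$. The two remaining factors depend on disjoint sets of entries, so they are independent under the product measure. Applying \eqref{eq:indep} to each of them gives
\[
\|\cT_{v,S}F\|_q^q\le(1+o(1))\,a^{q/2}\,\E|\eta_q|^j+e^{-\ell^8/3}.
\]
Now use Lemma~\ref{lem:eta} and $j^j\le e^jj!$. The additive error is absorbed by the factor $2$ in the statement, because $a(\delta/n)^j\ge e^{-O(\ell^5)}$.
\end{proof}

\end{document}
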